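# A Finiteness Theorem for Manifolds with Entire Grauert Tubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In each dimension, only finitely many diffeomorphism types of closed simply connected manifolds with finite $\pi_2$ carry a metric with an entire Grauert tube. Without the condition on $\pi_2$, every simply connected example is a free torus quotient of a member of a finite list. No bound on curvature, diameter or volume is assumed. In particular, all but finitely many diffeomorphism types of $S^3$-bundles over $S^4$ admit no entire Grauert tube, although they all admit nonnegative curvature. The proof gives a universal degree bound for the curvature invariants, which also shows that the metric is determined by a jet of bounded order at one point.

## 1. Introduction

A geodesic $\gamma$ of a closed Riemannian manifold $(M,g)$ defines a map $\mathbb C\to TM$, $t+i\tau\mapsto\tau\dot\gamma(t)$. One says that $(M,g)$ has an *entire Grauert tube* if $TM$ carries a complex structure making all these maps holomorphic [LS91, Sz91, GS91]. Two facts tie this condition to curvature.

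- A metric with an entire Grauert tube has nonnegative sectional curvature [LS91].
- Every biquotient of a compact Lie group has such a metric [A01].

This leads to the following problem.

**Question.** Which closed manifolds carry a metric with an entire Grauert tube? Does every manifold of nonnegative curvature carry one?

Burns [B82] conjectured that entire Grauert tubes are affine varieties. Building on Demailly [D85], Song [So26] proved that they are affine after removing a hypersurface. This circle of ideas led Totaro [T03] to ask whether nonnegative curvature is equivalent to the existence of a good complexification, that is, a real smooth affine variety homotopy equivalent to its real locus $M$ by inclusion. On the topological side, Chen [C24] proved rational ellipticity, and Suárez-Serrato [Su24] proved that the geodesic flow has zero entropy.

These results do not limit the number of examples. The $S^3$-bundles over $S^4$ form infinitely many homotopy types. They are rationally elliptic, have nonnegative curvature [GZ00], and have good complexifications [T03].

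We show that entire Grauert tubes are much scarcer. For simply connected $M$, let $\widehat M\to M$ be the principal torus bundle whose Chern classes form a basis of $H^2(M;\mathbb Z)$. Thus $\widehat M=M$ when $\pi_2(M)$ is finite.

**Theorem 1.1 (Finiteness).** *Fix $n$. As $M$ ranges over the closed simply connected $n$-manifolds admitting a metric with an entire Grauert tube, the manifolds $\widehat M$ fall into finitely many diffeomorphism types. In particular, only finitely many such $M$ have finite $\pi_2$, up to diffeomorphism.*

**Corollary 1.2.** *All but finitely many diffeomorphism types of $S^3$-bundles over $S^4$ admit no metric with an entire Grauert tube. In every dimension $n\ge6$, infinitely many homotopy types of closed simply connected manifolds of nonnegative curvature contain no manifold with an entire Grauert tube.*

The metrics themselves are also rigid.

**Theorem 1.3 (Finite determinacy).** *There is an integer $k(n)$ with the following property. Let $M,M'$ be closed simply connected Riemannian $n$-manifolds with entire Grauert tubes. If a linear isometry $T_xM\to T_{x'}M'$ carries $\nabla^i\mathrm{Rm}$ to $\nabla^i\mathrm{Rm}'$ for all $i\le k(n)$, then it is the differential of an isometry $M\to M'$.*

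### 1.1 Discussion of Theorem 1.1

The closest earlier result is Totaro's theorem that there are finitely many 2-connected biquotients in each dimension [T02]. Its proof uses the classification of compact Lie groups. Theorem 1.1 contains it and assumes no group action.

The form of our statement, and the use of $\widehat M$, come from the $\pi_2$-finiteness theorems of Petrunin–Tuschmann [PT99] and Fang–Rong [FR02]. Those theorems require bounded curvature and diameter. Such bounds are unavailable here: Szőke's spheres of revolution [Sz91] have entire tubes and collapse to an interval with unbounded curvature.

The Aloff–Wallach spaces show that one cannot replace $\widehat M$ by $M$. Lens spaces show that simple connectivity cannot be dropped. Theorem 1.3 is an analogue of Singer's theorem on homogeneous spaces [Si60].

The proof uses Song's theorem, but not Burns' conjecture. It has three steps.

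1. Song's theorem yields a canonical measure $\mu$ on $M$. Every eigenfunction of the associated Laplacian with eigenvalue $\nu$ extends to the tube with exponential growth rate at most $\sqrt\nu$. Compare [BOZ21] for diffusion operators with polynomial eigenfunctions.
2. In normal coordinates, the density of $\mu$ has only real zeros on every line through the origin. This forces $\mu$ to be doubling, with a constant depending only on $n$.
3. An analogue of Minkowski's second theorem then bounds the degree of the variety traced out by the curvature invariants, however collapsed the metric is. Semialgebraic triviality finishes the proof.

**Conventions and notation.** Throughout, $M$ is a closed, oriented, simply connected manifold of dimension $n\ge2$ with entire Grauert tube $X=TM$. We put $u(v)=|v|$, $E=u^2/2$ and $\|f\|=\max_M|f|$. The letter $C$ denotes constants depending only on $n$ and on any displayed parameters. Constants implied by $O(\cdot)$ may depend on $M$.

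We use these classical facts about an entire function $h$ of exponential type $\sigma$ [Le80].

- If $h$ is bounded by $1$ on $\mathbb R$, then $|h(z)|\le e^{\sigma|\operatorname{Im}z|}$ (Phragmén–Lindelöf), and $|h^{(k)}|\le\sigma^k$ on $\mathbb R$ (Bernstein).
- If $h$ is real and of polynomial growth on $\mathbb R$, it has $\sigma R/\pi+o(R)$ zeros in the right half-disc of radius $R$ (Cartwright).
- An entire quotient of two functions of type at most $\sigma$ has type at most a universal multiple of $\sigma$ (Lindelöf).

# Part I. Function Theory on the Tube

## 2. Review of Grauert tube theory

### 2.1 Leaves and Jacobi fields

The following facts are from [LS91, Sz91, L93]; see also [So26, §6].

The metric is real analytic and $X$ is Stein. Isometries act holomorphically on $X$, and $v\mapsto-v$ is antiholomorphic. For $w\in TM$, the geodesic $\gamma_w$ extends to the holomorphic curve $\gamma_w(t+i\tau)=\tau\dot\gamma_w(t)$, called a *leaf*. The canonical symplectic form is the Kähler form $\omega=2i\partial\bar\partial E$, and $i(\bar\partial-\partial)E$ is the Liouville form up to sign.

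Fix $x\in M$, an orthonormal basis $e_j$ of $T_xM$, and $0\ne w\in T_xM$. Let $\Xi_j,H_j$ be the Jacobi fields along $\gamma_w$ with initial data $(e_j,0)$ and $(0,e_j)$. They extend holomorphically along the leaf. At $z=i$ they are the horizontal and vertical lifts of $e_j$, so $\omega(\Xi_j,H_k)=\delta_{jk}$ there.

Off the real axis, both $\Xi$ and $H$ are complex frames. Write $\Xi=H\Psi_w(z)$. The matrix $\Psi_w$ is symmetric, $\operatorname{Im}\Psi_w<0$ on the upper half-plane, and $g(H,H)=(-\Psi_w')^{-1}$ on the real axis. The Herglotz representation gives

$$
-\Psi_w'(z)=A_\infty+\sum_k\frac{A_k}{(z-t_k)^2},\qquad
-\frac{\operatorname{Im}\Psi_w(z)}{\operatorname{Im}z}=A_\infty+\sum_k\frac{A_k}{|z-t_k|^2}.\tag{2.1}
$$

Here the $t_k$ are real, the matrices $A_k,A_\infty$ are real and positive semidefinite, and the pole at $0$ has coefficient $I$. As observed in [C24], this gives $-\Psi_w'(t)\ge t^{-2}I$. Hence $|H(t)c|\le|t||c|$, and $\exp_x$ is 1-Lipschitz.

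The map $\exp_x$ extends to an entire map $\mathbb C^n\to X$ with $\exp_x(zw)=\gamma_w(z)$. Indeed, for $f\in\mathcal O(X)$, Cauchy's estimates on leaves show that the homogeneous Taylor polynomials of $f\circ\exp_x$ decay faster than any exponential on the real unit ball, hence on the complex unit ball. Apply this to a closed embedding $X\subset\mathbb C^N$.

Since $H_j=z\,d\exp_x(e_j)$, the variable $v\in\mathbb C^n$ is a holomorphic coordinate on $X$ near every point $zw$ with $z\notin\mathbb R$. We call these *normal coordinates*.

### 2.2 Tame functions

A holomorphic function $h$ of the normal coordinates is *tame* if every derivative $(\partial^\alpha h)(zw)$ is $O(|z|^{N_\alpha})$ on $\operatorname{Im}z\ge1$, locally uniformly in $w\in\mathbb R^n\setminus0$. Tame functions form an algebra closed under differentiation. We say *tame on the strip* if the bounds hold for $1\le\operatorname{Im}z\le2$.

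**Lemma 2.1.**

*(a) All derivatives of $(w,z)\mapsto\gamma_w(z)$ grow polynomially on horizontal strips. The components of a holomorphic tensor field on $X$ are tame on the strip. So is the reciprocal of the component of a nowhere vanishing holomorphic $n$-form.*

*(b) If $h$ is tame on the strip and $h(zw)=O(|z|^N)$ on $\operatorname{Im}z\ge1$, locally uniformly in $w$, then $h$ is tame.*

*Proof.* (a) Fix a small $\varepsilon>0$. Every Jacobi field is the sum of one vanishing at $0$ and one vanishing at $\varepsilon$, with uniform bounds. So the differential of the geodesic flow, and its inverse, are $O(1+|t|)$. Variation of constants gives polynomial bounds for the higher derivatives.

On the strip, $\gamma_w(z)$ stays in a compact set. The real frame $H$ is the image of a basis of a fiber of $TM$ under the flow and a dilation. It therefore spans a Lagrangian subspace, so its Hermitian and real Gram matrices agree. Thus the complex frame $H$ has a polynomially bounded inverse, and (a) follows.

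(b) For large $N'$,

$$
h(zw)=\frac{z^{N'}}{2\pi i}\int_{\operatorname{Im}\zeta=1}\frac{h(\zeta w)\,d\zeta}{\zeta^{N'}(\zeta-z)}.
$$

For $\operatorname{Im}z\ge2$, differentiate in $w$ under the integral. ∎

The dual metric $g^{-1}$ extends to a holomorphic tensor on $X$ (cf. [So26, Theorem 7.1]). Indeed, $-H\Psi'H^{t}$ defines a real analytic tensor on $X\setminus M$ which agrees with the holomorphic extension near $M$. In normal coordinates,

$$
g^{ab}(zw)=-z^2\Psi_w'(z),\qquad \textstyle\sum_b g^{ab}v_b=v_a,\tag{2.2}
$$

the second identity being the Gauss lemma. A Killing field $K$ also extends to $X$. It restricts to a Jacobi field, so its components are $z(\Psi_w(z)K(x)+\nabla_wK)$. By (2.1) and Lemma 2.1, *the components of $g^{-1}$ and of all Killing fields are tame.*

### 2.3 Polynomials

Let $F_\lambda$ be the space of real functions on $M$ that extend holomorphically to $X$ with $f=O(e^{\lambda u})$. Put $\mathcal F=\bigcup_\lambda F_\lambda$. For $f\in F_\lambda$,

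$$
|f|\le\|f\|e^{\lambda u},\qquad \Big|\frac{d^k}{dt^k}f(\gamma_w(t))\Big|\le(\lambda|w|)^k\|f\|.\tag{2.3}
$$

Consequently $F_\lambda$ is finite-dimensional, $F_0=\mathbb R$, and $F_\lambda=\bigcap_{\lambda'>\lambda}F_{\lambda'}$.

Write $v\cdot v=\sum v_a^2$, with $\sqrt{v\cdot v}=z|w|$ at $v=zw$. By Lemma 2.1 and Phragmén–Lindelöf, a function $f\in\mathcal O(X)$ lies in $F_\lambda\otimes\mathbb C$ if and only if $e^{i\lambda\sqrt{v\cdot v}}f$ is tame for every $x$.

## 3. The canonical volume form

Our starting point is the following form of Song's theorem [So26, Theorem 1.3, Propositions 3.4 and 4.9]. It is stated there with the larger volume form $(2i\partial\bar\partial\cosh u)^n$ in place of $\omega^n$.

**Theorem 3.1 (Song).** *There is a holomorphic map $F=(b,f_1,\dots,f_N):X\to\mathbb C^{N+1}$, with $b\not\equiv0$, which maps $U=X\setminus b^{-1}(0)$ biholomorphically onto a smooth Zariski open subset of an irreducible affine variety. Each component $f$ of $F$ satisfies $\int_X|f|^pe^{-Au}\omega^n<\infty$ for some $p,A>0$.*

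These components lie in $\mathcal F\otimes\mathbb C$. Indeed, by invariance of the Liouville measure and Fubini's theorem,

$$
\int_{\mathbb C}|f(\gamma_w(z))|^p\,e^{-A|\operatorname{Im}z|}\,(1+|\operatorname{Re}z|^2)^{-1}<\infty
$$

for almost every unit vector $w$. The mean value inequality and Phragmén–Lindelöf give $|f|\le\|f\|e^{Au/p}$ on these leaves, hence everywhere.

For a nowhere vanishing holomorphic $n$-form $\Omega$ on $X$, write

$$
\Omega|_M=\rho\,d\mathrm{vol}_g,\qquad \exp_x^*\Omega=\rho(x)\,j_x(v)\,dv_1\wedge\dots\wedge dv_n .
$$

For real $v$ we have $j_x(v)=\rho(\exp_xv)\det(d\exp_x)_v/\rho(x)$, which is bounded. The zeros of $z\mapsto j_x(zw)$ are real. They are the conjugate times along $\gamma_w$, with their multiplicities.

**Proposition 3.2.** *There is such a form $\Omega$, unique up to a constant, for which every $z\mapsto j_x(zw)$ has exponential type. It can be normalized so that $\rho>0$, and $\rho$ is then invariant under isometries. Moreover, $|j_x(zw)|$ is nondecreasing in $\operatorname{Im}z\ge0$, and $\log j_x$ and $1/j_x$ are tame.*

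*Proof.* Let $\overline U$ be a smooth projective compactification of $U$ with boundary divisors $D_i$. Rational functions and forms on $\overline U$ are meromorphic on $X$.

A holomorphic 1-form on $\overline U$ pulls back under the meromorphic map $X\dashrightarrow\overline U$ to a closed holomorphic form on $X$. This form is exact, since $X$ is simply connected. As $H^1(\overline U)$ injects into $H^1(U)$, Hodge theory gives $H^1(\overline U)=0$. Hence $\operatorname{Pic}\overline U$ injects into $H^2(\overline U;\mathbb Z)$. The exact sequence

$$
0\to H^1(U;\mathbb Z)\to\textstyle\bigoplus_i\mathbb ZD_i\to H^2(\overline U;\mathbb Z)\to H^2(U;\mathbb Z)
$$

now shows two things. An algebraic line bundle on $U$ with $c_1=0$ is trivial, and every class in $H^1(U;\mathbb Z)$ is represented by an invertible regular function.

Since $M$ is orientable, $K_X$ has a continuous nowhere vanishing section $\Omega_0$. So $U$ has a nowhere vanishing regular $n$-form $\Omega$. After dividing by an invertible regular function, we may assume that $\Omega/\Omega_0:U\to\mathbb C^*$ is null-homotopic. Then the meromorphic form $\Omega$ has order zero along every component of $b^{-1}(0)$. It is therefore holomorphic and nowhere zero on $X$.

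Write $B\Omega=A\,dh_1\wedge\dots\wedge dh_n$, where $A,B,h_i$ are polynomials in the components of $F$ and $B\not\equiv0$. If $B(x)\ne0$, then $j_x(zw)$ is an entire quotient of functions of type $O(|w|)$. So it has type $O(|w|)$, uniformly in $x$. The resulting Phragmén–Lindelöf bound extends to all $x$ by continuity.

If $e^h\Omega$ is another such form, then $h$ is affine on every leaf and bounded on $M$, hence constant. Applying this uniqueness to the conjugate form and to pullbacks by isometries gives the assertions on $\rho$.

Finally, Hadamard's factorization gives $\operatorname{Im}\partial_z\log j_x(zw)\le0$ on the upper half-plane. This proves the monotonicity, so $1/j_x$ is polynomially bounded by Lemma 2.1(a). It also gives $\log j_x(zw)=O(|z|^3)$ on $\operatorname{Im}z\ge1$, by the Herglotz representation. Apply Lemma 2.1(b). ∎

From now on we put

$$
\mu=\rho\,d\mathrm{vol}_g,\qquad P=\rho^2,\qquad \delta(w)=\text{the exponential type of }z\mapsto j_x(zw).
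$$

By Cartwright's theorem, $\delta(w)/\pi$ is the density of conjugate points along $\gamma_w$. The function $P=\Omega^2\cdot\det g^{-1}$ is holomorphic on $X$. Its zero set is the tube singularity of [So26].

## 4. Eigenfunctions are polynomials

Let $Lf=\rho^{-1}\operatorname{div}(\rho\nabla f)$ and $\Gamma(f,h)=\langle\nabla f,\nabla h\rangle$. The operator $L$ is self-adjoint on $L^2(\mu)$ and has holomorphic coefficients on $X$. In normal coordinates it is $j_x^{-1}\partial_a(j_xg^{ab}\partial_b)$, whose coefficients are tame. Therefore

$$
LF_\lambda\subset F_\lambda,\qquad \Gamma(F_\lambda,F_{\lambda'})\subset F_{\lambda+\lambda'}.\tag{4.1}
$$

**Proposition 4.1.** *If $Lf=-\nu f$ on $M$ and $f$ is real, then $f\in F_{\sqrt\nu}$.*

*Proof.* The algebra $\mathcal F$ separates the points of $M\cap U$, which has full measure. So it is dense in $L^2(\mu)$. By (4.1) it is spanned by eigenfunctions, hence it contains all of them.

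It remains to show that $f\notin F_\lambda$, $\lambda>0$, implies $\nu\ge\lambda^2$. For small $\varepsilon>0$, the function $\log|f|-\lambda u-\varepsilon u^2$ attains its maximum at a point $\zeta$ with $\tau=u(\zeta)>0$. Since $u\le\tau/2+u^2/2\tau$, with equality at $\zeta$, this point also maximizes $\log|f|-\eta E$, where $\eta=\lambda/\tau+2\varepsilon$.

Use normal coordinates $v=a+ib$ at the base point $x$ of $\zeta$. The set $\{a=0\}$ is the fiber $T_xM$. On it, $E=|b|^2/2$, and $\partial_aE=0$ because the Liouville form vanishes on fibers. Hence

$$
E+\tfrac12\operatorname{Re}(v\cdot v)=\tfrac12a^tW(b)a+O(|a|^3),\qquad W_{jk}=\omega(\partial_{a_j},\partial_{b_k}).
$$

At $v=ib$ we have $H_k=\partial_{b_k}$, and $\Xi_j$ has $a$-component $Be_j$, where $B=-\operatorname{Im}\Psi_b(i)$. The fiber is Lagrangian and $\omega(\Xi_j,H_k)=\delta_{jk}$, so $W=B^{-1}$.

Put $h=\log f+\frac\eta2\,v\cdot v$. By maximality,

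$$
\operatorname{Re}h-\operatorname{Re}h(\zeta)\le\tfrac\eta2\,a^tB^{-1}a+O(|v-v(\zeta)|^3).
$$

Thus $dh(\zeta)=0$, and the holomorphic Hessian $S$ of $h$ at $\zeta$ satisfies $|\xi^tS\xi|\le\eta\,\xi^*B^{-1}\xi$ for all $\xi\in\mathbb C^n$. On the other hand, (2.1) and (2.2) give $|\sum g^{ab}\xi_a\xi_b|\le\xi^*B\xi$.

The operator norm of a complex symmetric matrix equals the maximum modulus of its quadratic form on the unit sphere. So $|Lh(\zeta)|=|\sum g^{ab}S_{ab}|\le n\eta$. Using the Gauss lemma, at $\zeta$ we obtain

$$
-\nu=L\log f+\Gamma(\log f,\log f)=Lh-\eta\Big(n+\sum_a v_a\partial_a\log j_x\Big)-\eta^2\tau^2.
$$

The real part of the sum is nonnegative by Proposition 3.2. Hence $\nu\ge\eta^2\tau^2\ge\lambda^2$. ∎

## 5. Convexity and doubling

### 5.1 Functions with real zeros

**Lemma 5.1.** *Let $h$ be real analytic on $\mathbb R^n$ with $h(0)>0$. Suppose every $t\mapsto h(tv)$ extends to an entire function of exponential type with only real zeros. Then $\mathcal D(h)=\{v:h>0\text{ on }[0,v]\}$ is convex, and $\log h$ is concave on it.*

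*Proof.* Let $h_k$ be the homogeneous Taylor polynomials of $h$, and put

$$
h^{(d)}=\sum_{k\le d}\frac{d!}{(d-k)!\,d^k}\,h_k.
$$

On each line through $0$ these are the Jensen polynomials. By the Pólya–Schur theorem they have only real zeros and converge locally uniformly to $h$ on that line [Le80, Ch. VIII]. The homogenization of $h^{(d)}$ is therefore hyperbolic, and Gårding's theorem [G59] gives the conclusion for $h^{(d)}$.

If $v_0,v_1\in\mathcal D(h)$, they lie in $\mathcal D(h^{(d)})$ for large $d$. For $v_s=(1-s)v_0+sv_1$ and $s,t\in[0,1]$, we get $h^{(d)}(tv_s)\ge h^{(d)}(tv_0)^{1-s}h^{(d)}(tv_1)^s$. Let $d\to\infty$. ∎

In particular, the nonfocal domain $\mathcal N_x=\mathcal D(j_x)$ is convex and $j_x$ is log-concave on it.

The next lemma follows the method of Figalli–Rifford [FiR09] and Kim–McCann [KM12]. A general implication from the Ma–Trudinger–Wang condition to this kind of convexity is given in [OA26]; here a direct proof is short.

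**Lemma 5.2.** *The set $I_x=\{v\in T_xM:d(x,\exp_xv)=|v|\}$ is convex.*

*Proof. Step 1.* For $y\in M$ and $w\in\mathcal N_y$, let $\ell_w(y')$ be half the squared length of the geodesic from $y'$ to $\exp_yw$ near the one defined by $w$. At $y$, its gradient is $-w$ and its Hessian is $\Psi_w(1)$. Fix $0\ne\xi\in T_yM$. We claim that $Q(w)=\langle\Psi_w(1)\xi,\xi\rangle$ is concave on $\mathcal N_y$.

Let $a$ be an affine function with $a(0)=1$. Then

$$
(Q+a)(zw)=z\Big(\langle\Psi_w(z)\xi,\xi\rangle+\frac1z+a(w)-1\Big).
$$

The bracket has negative imaginary part on the upper half-plane. By Cramer's rule, the entries of $z^nj_y(zw)\Psi_w(z)$ are, up to a constant, values of $\Omega$ on Jacobi fields. Together with (2.1) and Lemma 2.1(a), this shows that $h=j_y\cdot(Q+a)$ satisfies the hypotheses of Lemma 5.1.

Given linearly independent $w_0,w_1\in\mathcal N_y$ and $\varepsilon>0$, choose $a$ with $(Q+a)(w_i)=\varepsilon$. For $w=w_i$ the bracket decreases on $(0,1]$, so $w_i\in\mathcal D(h)$. Hence $Q+a>0$ on $[w_0,w_1]$. Letting $\varepsilon\to0$ proves concavity on this segment. Dependent pairs follow by continuity.

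*Step 2.* We show that $\vartheta(v)=d(x,\exp_xv)^2-|v|^2$ is concave on $\mathcal N_x$. Since $\vartheta\le0$ and $I_x$ is its zero set in $\overline{\mathcal N_x}$, this proves the lemma.

Fix $v\in\mathcal N_x$ and $e\in T_xM$. Put $c(t)=\exp_x(v+te)$ and $y=c(0)$. By Step 1,

$$
\widetilde Q(w)=\frac{d^2}{dt^2}\Big|_{t=0}\ell_w(c(t))=\langle\Psi_w(1)\dot c,\dot c\rangle-\langle w,\nabla_t\dot c\rangle
$$

is concave on $\mathcal N_y$. At $w_0=-\dot\gamma_v(1)$ it equals $|e|^2$. Moreover $w_0$ is a critical point: the gradient of $\ell_w(c(t))$ with respect to the endpoint $\exp_yw$, taken at $x$, is $-(v+te)$, which is affine in $t$. Hence $\widetilde Q\le|e|^2$ on $\mathcal N_y$.

Let $w_1$ be a minimizing vector from $y$ to $x$, and let $0<\varepsilon<1$. Then $(1-\varepsilon)w_1\in\mathcal N_y$. The triangle inequality gives, near $y$,

$$
\tfrac12d(x,\cdot)^2\le(1-\varepsilon)^{-1}\ell_{(1-\varepsilon)w_1}+\tfrac\varepsilon2|w_1|^2,
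$$

with equality at $y$. So $\vartheta(v+te)$ has an upper barrier at $t=0$ with second derivative at most $2\varepsilon|e|^2/(1-\varepsilon)$. Concavity follows. ∎

### 5.2 The doubling property

**Proposition 5.3.** *For all $x\in M$ and $r>0$, we have $\mu(B(x,2r))\le C\mu(B(x,r))$.*

*Proof.* Consider

$$
\Theta_s(x)=\int_Me^{-d(x,y)^2/2s}\,d\mu(y)=\rho(x)\int_{I_x}e^{-|v|^2/2s}j_x(v)\,dv.
$$

The cut locus has measure zero, so $\Theta$ is $C^1$ in $(x,s)$. Let $\mathbb E$ denote the mean with respect to the normalized integrand on $I_x$. Then $\nabla\log\Theta=\mathbb Ev/s$ and $\partial_s\log\Theta=\mathbb E|v|^2/2s^2$.

The integrand is a Gaussian times a log-concave function on a convex set. The Brascamp–Lieb inequality [BL76] gives $\mathbb E|v|^2-|\mathbb Ev|^2\le ns$, that is,

$$
\partial_s\log\Theta\le\frac n{2s}+\frac12|\nabla\log\Theta|^2.\tag{5.1}
$$

Let $A=\sup_{x,s}\log(\Theta_{2s}(x)/\Theta_s(x))$, which is finite by compactness. We bound this ratio at $(x_0,s_0)$, rescaling the metric so that $s_0=1$.

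Solve $\dot x=-\nabla\log\Theta_s(x)$ on $[1,6]$ with $x(1)=x_0$. Put $y=x(6)$, $D=d(x_0,y)$ and $c=\frac n2\log6$. Integrating (5.1) along this curve gives

$$
\log\Theta_6(y)\le\log\Theta_1(x_0)+c-D^2/10.\tag{5.2}
$$

The triangle inequality gives, for $s>s'$,

$$
\log\Theta_s(y)\ge\log\Theta_{s'}(x_0)-\frac{D^2}{2(s-s')}.\tag{5.3}
$$

Take $(s,s')=(12,1)$ and use $\log\Theta_{12}(y)\le\log\Theta_6(y)+A$. With (5.2), this yields $D^2\le20(A+c)$. Next take $(s,s')=(6,2)$. We obtain

$$
\log\frac{\Theta_2(x_0)}{\Theta_1(x_0)}\le c+\frac{D^2}{40}\le c+\frac{A+c}2.
$$

Taking the supremum gives $A\le3c$.

Choose $R=R(n)$ with $e^{A-R^2/4}\le\frac12$. The region $d(x,\cdot)\ge R\sqrt s$ contributes at most $e^{-R^2/4}\Theta_{2s}\le\frac12\Theta_s$ to $\Theta_s$. Therefore

$$
\mu(B(x,2R\sqrt s))\le e^{2R^2}\Theta_s(x)\le2e^{2R^2}\mu(B(x,R\sqrt s)).\qquad∎
$$

# Part II. Degree Bounds and Finiteness

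Let $G$ be the group of orientation-preserving isometries of $M$. Let $Z\subset G$ be the centralizer of the identity component of $G$, and let $T$ be the identity component of $Z$.

Then $T$ is a torus, and $M/T$ is an Alexandrov space of nonnegative curvature and dimension $q=n-\dim T\ge1$. We use its $q$-dimensional Hausdorff measure and the Bishop–Gromov inequality [BGP92].

## 6. Successive minima of polynomials

### 6.1 A Minkowski inequality

Let $F_\lambda^T$ be the space of $T$-invariant elements of $F_\lambda$, and let $d(\lambda)$ be the generic rank of their differentials. Eigenfunction expansions converge in $C^\infty$, so $d(\lambda)=q$ for large $\lambda$ by Proposition 4.1. Define

$$
\lambda_i=\min\{\lambda:d(\lambda)\ge i\}>0,\qquad 1\le i\le q.
$$

**Proposition 6.1.** $\lambda_1\cdots\lambda_q\operatorname{Vol}(M/T)\le C$.

*Proof.* Let $N(r)$ be the largest size of an $r$-separated subset of $M/T$. Bishop–Gromov gives $N(r/2)\le CN(r)$ and $\operatorname{Vol}(M/T)\le CN(r)r^q$. We claim that

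$$
N(C/\lambda)\le\dim F_\lambda^T,\qquad \dim F_\lambda^T\le C\,N(r)\,(\lambda r)^{d(\lambda)}\quad\text{if }\lambda r\ge1.\tag{6.1}
$$

For the first inequality, take $r$-separated orbits $Tx_i$. The functions $\max(0,\,r/2-d(\cdot,Tx_i))$ are positive on disjoint sets. By a covering argument, Proposition 5.3 also holds for tubes around orbits, so their Rayleigh quotients are at most $C/r^2$. Apply the min-max principle to invariant functions, and then Proposition 4.1.

For the second, choose $N(r)$ orbits that are $2r$-dense and on which the rank equals $d(\lambda)$. Near a point of such an orbit, every element of $F_\lambda^T$ is a function of $d(\lambda)$ fixed coordinates. Vanishing to order $k$ along the orbit therefore imposes at most $\binom{k+d(\lambda)}{d(\lambda)}$ linear conditions. If $f$ satisfies all these conditions, then (2.3) and Taylor's formula give $\|f\|\le(2\lambda r)^k\|f\|/k!$. For $k=\lceil6\lambda r\rceil$ this forces $f=0$, proving (6.1).

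Taking $\lambda=\lambda_1/2$ gives $N(1/\lambda_1)\le C$. Next,

$$
N(1/\lambda_{i+1})\le C\,N(1/\lambda_i)\,(\lambda_{i+1}/\lambda_i)^i.
$$

This is clear if $\lambda_{i+1}\le2\lambda_i$. Otherwise use (6.1) with $\lambda=\lambda_{i+1}/2$ and $r=1/\lambda_i$. Multiplying these inequalities gives $N(1/\lambda_q)\le C\lambda_q^q/(\lambda_1\cdots\lambda_q)$. ∎

### 6.2 Conjugate points in the direction of a gradient

The next proof uses the observation of Mendes–Radeschi [MR20] that an algebra closed under $\Gamma$ defines a Riemannian foliation.

**Lemma 6.2.** *For each $\lambda>0$ there is a dense open set of points $x$ such that $\delta(w)\le C\lambda|w|$ whenever $w=\nabla f(x)$ with $f\in F^T_\lambda$.*

*Proof.* Replacing $\lambda$ by $2^k\lambda$ for some $k\le n$, we may assume $d(2\lambda)=d(\lambda)=:d$. The case $d=0$ is trivial. Let $x$ be a point where $F^T_\lambda$ has rank $d$. Choose $h=(h_1,\dots,h_d)$ in $F^T_\lambda$ with independent differentials at $x$, and write $w=\sum c^0_a\nabla h_a(x)$.

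By (4.1), each $\Gamma(h_a,h_b)$ is a function of $h$ near $x$. So $h$ is a Riemannian submersion near $x$, for a suitable metric on the target. Let $\mathcal L$ be a small connected piece of its fiber through $x$, with normal exponential map

$$
e(y,c)=\exp_y\Big(\sum c_a\nabla h_a(y)\Big),\qquad y\in\mathcal L,\ c\in\mathbb R^d.
$$

For small $c$, the functions $h\circ e$ and $\Gamma(h_a,h_b)\circ e$ do not depend on $y$. Also, the velocity of $t\mapsto e(y,tc)$ is linearly dependent with the $\nabla h_a$. By analyticity these statements hold for all $c$.

Define $D(t)=\det\partial_c\big[h(e(x,tc))\big]_{c=c^0}$. By Section 2.3, it extends to an entire function of type at most $d\lambda|w|$, with polynomial growth on $\mathbb R$. It is nonzero for small $t\ne0$.

We claim that if $D(t_0)\ne0$, then $t_0$ is not a focal time of $\mathcal L$ along $\gamma_w$. Let $(\dot y,\dot c)$ lie in the kernel of $de$ at $(x,t_0c^0)$. Applying $dh$ gives $\dot c=0$. Near $t_0$ the $\nabla h_a$ are independent along $\gamma_w$. So the geodesics $e(y,tc^0)$, for $y$ near $x$, are integral curves of one time-dependent field $\sum c_a(t)\nabla h_a$. The Jacobi field defined by $\dot y$ thus solves a linear first-order equation near $t_0$. It vanishes at $t_0$, hence identically, and $\dot y=0$.

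By the Morse index theorem, the number of conjugate points in $(0,R)$ is at most the number of focal points of $\mathcal L$, both counted with multiplicity. The latter is at most $n$ times the number of zeros of $D$. Cartwright's theorem gives $\delta(w)\le nd\lambda|w|$. ∎

### 6.3 Sampling

For an integer $m\ge0$, let $V_m$ be the space of real $T$-invariant functions on $M$ that extend holomorphically to $X$, with $f/j_x^m$ tame for every $x$. By Proposition 3.2,

$$
V_m\subset V_{m+1},\qquad V_mV_{m'}\subset V_{m+m'},\qquad LV_m\subset V_m.
$$

For $f\in V_m$, the function $f\circ\gamma_w$ has type at most $m\delta(w)$. Hence $V_m$ is finite-dimensional and

$$
|df(w)|\le m\,\delta(w)\|f\|.\tag{6.2}
$$

**Proposition 6.3.** *For all sufficiently large $m$, there is a set of at most $Cm^q$ points of $M$ on which no nonzero element of $V_m$ vanishes identically.*

The threshold for $m$ may depend on $M$, but $C$ does not.

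*Proof.* Choose $f_i\in F^T_{\lambda_i}$, $1\le i\le q$, with generically independent differentials. Let $\mathcal U\subset M/T$ be the set of principal orbits on which they are independent. It is open and of full measure. Let $e_1,\dots,e_q$ be the Gram–Schmidt frame of $\nabla f_1,\dots,\nabla f_q$.

Let $f\in V_m$ with $\|f\|=1$. By Lemma 6.2, (6.2) and continuity, $|df(e_i)|\le Cm\lambda_i$ on $\mathcal U$. Let $g'$ be the metric on $\mathcal U$ for which the vectors $e_i/\lambda_i$ are orthonormal. Then

$$
|df|_{g'}\le Cm,\qquad \operatorname{Vol}(\mathcal U,g')=\lambda_1\cdots\lambda_q\operatorname{Vol}(M/T)\le C.
$$

Also $f$ is $Cm\lambda_q$-Lipschitz on all of $M/T$.

Fix a small $c=c(n)>0$. Let $\mathcal U_\varepsilon$ be the compact set of points at distance at least $\varepsilon$ from the complement of $\mathcal U$. For large $m$, it is covered by $Cm^q$ balls of $g'$-radius $c/m$.

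The $2\varepsilon$-neighborhood of the complement of $\mathcal U$ has volume tending to $0$ with $\varepsilon$. By Bishop–Gromov, small balls of radius $r$ in $M/T$ have volume at least $c(M)r^q$. So, for a fixed small $\varepsilon$ and large $m$, the complement of $\mathcal U_\varepsilon$ is covered by $m^q$ balls of radius $c/(m\lambda_q)$.

If $f$ vanished at all the centers, we would get $\|f\|\le\frac12$. ∎

## 7. The variety of curvature invariants

Let $Y$ be the bundle of oriented orthonormal frames of $M$, and put $r=\dim Y-\dim T=q+\dim O(n)$. Fix a basis $K_1,\dots,K_l$ of the Killing fields, so that $l\le n(n+1)/2$. Taking components in an orthonormal frame defines equivariant maps

$$
\mathsf R_k=(\mathrm{Rm},\nabla\mathrm{Rm},\dots,\nabla^k\mathrm{Rm}),\qquad
\Lambda_k=(\mathsf R_k,\,K_1,\nabla K_1,\dots,K_l,\nabla K_l)
$$

from the full orthonormal frame bundle to representations of $O(n)$.

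We recall three facts from Cartan's equivalence method (see [KN63, Ch. VI] and [Si60]). Let $\mathsf X_a$ be the canonical horizontal and vertical vector fields on $Y$.

- **(E1)** $\mathsf X_a\mathsf R_k$ is a universal linear function of $\mathsf R_{k+1}$.
- **(E2)** If $\mathsf R_{k+1}$ is locally a function of $\mathsf R_k$, then so is every $\mathsf R_{k'}$. These functions are determined by the first one, by the chain rule.
- **(E3)** Two frames of closed simply connected analytic Riemannian manifolds at which all $\mathsf R_k$ agree are related by an isometry.

The generic rank of $\mathsf R_k$ therefore stabilizes by $k_0=\dim Y$, at the value $r_0=\dim Y-\dim G$.

Wherever $\mathsf R_k$ has rank $r_0$, the kernel of $d\mathsf R_k$ is tangent to the $G$-orbit. The derivative of the components of $K_i$ along a Killing field $K$ is given by $[K,K_i]$. So at such a frame the kernel of $d\Lambda_k$ is the tangent space of the $T$-orbit, and $\Lambda_k$ has rank $r$.

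Fix $k\ge k_0$.

**Lemma 7.1.** *There is an integer $\kappa=\kappa(n,k)$ such that $P^{\kappa m}p(\Lambda_k)\in V_{2\kappa m}$ for every $O(n)$-invariant real polynomial $p$ of degree at most $m$.*

*Proof.* By Weyl's theorem, $p(\Lambda_k)$ is a linear combination of complete contractions of at most $m$ of the given tensors. For suitable $\kappa$, in any chart, $\det(g^{ab})^{\kappa m}p(\Lambda_k)$ is thus a polynomial in $g^{ab}$, the components of the $K_i$, and their derivatives. Since $P=\Omega^2\cdot\det g^{-1}$, the function $P^{\kappa m}p(\Lambda_k)$ is holomorphic on $X$.

In normal coordinates, $P=\rho(x)^2j_x^2\det(g^{ab})$. The function is therefore $j_x^{2\kappa m}$ times a tame function. It is $T$-invariant because $T$ fixes every $K_i$. ∎

Let $\mathcal W_m$ be the span of the functions $f\cdot p(P^\kappa\Lambda_k)$ on the full frame bundle, where $f\in V_m$ and $p$ is any real polynomial of degree at most $m$. Then $\mathcal W_m\mathcal W_{m'}\subset\mathcal W_{m+m'}$.

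**Lemma 7.2.** *For all sufficiently large $m$, $\dim\mathcal W_m\le C(n,k)\,m^r$.*

*Proof.* Let $\phi\in\mathcal W_m$. By Lemma 7.1, the integral of $\phi^2$ over the fibers lies in $V_{m'}$, where $m'=(2+4\kappa)m$. So $\phi=0$ if it vanishes on the fibers over the $C(n,k)m^q$ points given by Proposition 6.3.

On each fiber, $\phi$ is a polynomial on $O(n)$ of degree at most $(k+4)m$. Vanishing there imposes at most $C(n,k)m^{\dim O(n)}$ conditions. ∎

We can now prove the main estimate.

**Theorem 7.3 (Degree bound).**

*(a) The complex Zariski closure of $\Lambda_k(Y)$ is irreducible, of dimension $r$ and of degree at most $C(n,k)$.*

*(b) Let $p$ be a real polynomial of degree at most $m$ with $p(\Lambda_k)\not\equiv0$ on $Y$. Then $p(\Lambda_k)$ vanishes to order at most $C(n,k,m)$ at every point of $Y$.*

*Proof.* (a) The closure is irreducible because $Y$ is connected and $\Lambda_k$ is analytic. Its dimension is at least the rank $r$. Multiplication by $P^{\kappa m}$ maps the polynomials of degree at most $m$ in $\Lambda_k$ into $\mathcal W_{2\kappa m}$. So its Hilbert function is eventually at most $C(n,k)m^r$, which proves (a).

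(b) We first show that

$$
\dim V_m\le C(n,m)\quad\text{for every }m.\tag{7.1}
$$

Let $W$ be the space of functions on $Y$ spanned by $V_m$, by $P^\kappa$, and by the components of $P^\kappa\Lambda_{k_0}$, where $\kappa=\kappa(n,k_0)$. It defines an irreducible nondegenerate projective variety of dimension at least $r$. The $s$-fold products of elements of $W$ lie in $\mathcal W_{s(m+2\kappa)}$. By Lemma 7.2, the variety has dimension $r$ and degree at most $C(n,m)$. The classical inequality $\deg\ge\operatorname{codim}+1$ gives (7.1).

Next let $f\in V_m$ be nonzero and nonnegative, vanishing to order $2s$ at a point. Its leading Taylor polynomial has positive spherical mean. Hence $L^if$ vanishes to order exactly $2s-2i$ for $0\le i\le s$. These elements of $V_m$ are linearly independent, so $s\le C(n,m)$.

Now let $J^+(x)$ and $J^-(x)$ be the integrals of $p(\Lambda_k)^2$ over the positive and negative frames at $x$. Both $J^++J^-$ and $J^+J^-$ are $O(n)$-invariant polynomials in $\Lambda_k$ of degree at most $4m$. Use the first if $J^-\equiv0$, and the second otherwise. By Lemma 7.1 and the preceding paragraph, $J^+$ vanishes to order at most $C(n,k,m)$ everywhere.

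Finally, trivialize $Y$ near a point of $M$ and expand $p(\Lambda_k)$ in the base coordinates. The coefficients are polynomials on $SO(n)$ of degree at most $(k+4)m$. A nonzero such polynomial vanishes to order at most $C'=C'(n,k,m)$ at any point. So if $p(\Lambda_k)$ vanishes to order $s$ at one frame, all coefficients of order less than $s-C'$ vanish identically. Then $J^+$ vanishes to order at least $s-C'$, which bounds $s$. ∎

## 8. Proofs of the main theorems

### 8.1 Finite determinacy

**Lemma 8.1.** *There is $k_1=k_1(n)\ge k_0$ such that $\mathsf R_{k_1}$ has rank $r_0$ at every point of $Y$.*

*Proof.* Let $\alpha\not\equiv0$ be a wedge product of the differentials of $r_0$ components of $\mathsf R_{k_0}$. By (E1), its coefficients in the frame $\mathsf X_a$ are polynomials of bounded degree in $\mathsf R_{k_0+1}$.

By Theorem 7.3(b), at any given frame some iterated Lie derivative of $\alpha$ along the $\mathsf X_a$, of order $s\le C$, is nonzero. This derivative is a linear combination of wedge products of differentials of $r_0$ components of $\mathsf R_{k_0+s}$. ∎

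*Proof of Theorem 1.3.* Put $k=k_1+1$. Suppose $\mathsf R_{k+s}(e)=\mathsf R'_{k+s}(e')$ for frames $e,e'$ of $M,M'$, with orientations chosen to make both positive. We show that $e,e'$ are related by an isometry if $s\ge C$.

By (E1), the differentials of $\mathsf R_{k_1}$ and $\mathsf R'_{k_1}$ at these frames agree. So both maps have the same constant rank $r_0$. Choose $r_0$ components $x=(x_1,\dots,x_{r_0})$ with independent differentials there. Locally,

$$
\mathsf R_k=\phi(x),\qquad \mathsf R'_k=\phi'(x).
$$

By the chain rule and (E1), the derivatives of $\phi$ of order $i$ are universal rational functions of $\mathsf R_{k+i}$. Hence $\phi-\phi'$ vanishes to order greater than $s$ at $x(e)$.

Let $t$ be a component of $\mathsf R_k$, given locally by $\phi_t(x)$. The Zariski closure of $(x,t)(Y)$ is the closure of a linear projection of the variety in Theorem 7.3(a), and it has dimension $r_0$. So $x$ and $t$ satisfy an irreducible real polynomial relation $p(x,t)=0$ of degree at most $C$, with $\partial_tp\not\equiv0$ on $Y$.

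The function $p(x,\phi_t'(x))$ is a polynomial in $\mathsf R'_k$ vanishing to order greater than $s$. For $s\ge C$, Theorem 7.3(b) applied to $M'$ shows that it is identically zero.

Suppose $\phi_t\not\equiv\phi_t'$. Dividing the identity $p(x,\phi_t)-p(x,\phi'_t)=0$ by $\phi_t-\phi_t'$ gives

$$
\partial_tp(x,\phi_t)=O(|\phi_t-\phi_t'|).
$$

For $s\ge C$, this contradicts Theorem 7.3(b) on $M$. Thus $\phi=\phi'$, and (E2) and (E3) give the isometry. ∎

### 8.2 Finiteness

**Lemma 8.2.** *Fix an orthogonal representation of $SO(n)$ and integers $r\ge1$ and $D$. The compact invariant smooth $r$-dimensional submanifolds that are semialgebraic of complexity at most $D$ fall into finitely many equivariant diffeomorphism types.*

*Proof.* By the Tarski–Seidenberg theorem, the compact invariant $C^2$ submanifolds of this dimension and complexity form a semialgebraic family. Their reach is a positive semialgebraic function of the parameter.

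By Hardt's theorem [BCR98, Theorem 9.3.2], the parameter set splits into finitely many connected pieces on which the family is topologically trivial and the reach is continuous. On each piece, nearby members are Hausdorff close and have reach bounded below. Nearest-point projection between them is then a $C^1$ diffeomorphism (cf. [F59, §4]), and it is equivariant.

So each piece contains one equivariant $C^1$ type. Between smooth members, an equivariant $C^1$ diffeomorphism can be made smooth by approximation, averaging and projection. ∎

*Proof of Theorem 1.1.* Fix $k\ge k_1$ for which Theorem 1.3 holds. The compact group $Z$ acts freely on $Y$. Put $B=Y/Z$, a closed $SO(n)$-manifold of dimension $r$.

*Step 1: $\Lambda_k$ embeds $B$.* It is an immersion by Lemma 8.1. If $\Lambda_k(e)=\Lambda_k(e')$, Theorem 1.3 gives an element of $G$ taking $e$ to $e'$. It preserves every $K_i$, since a Killing field is determined by its 1-jet at a point. So it lies in $Z$.

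*Step 2: there are finitely many $B$.* Choose $r$ generically independent components $x$ of $\Lambda_k$. By Theorem 7.3(a), each remaining component $t_i$ satisfies an irreducible relation $p_i(x,t_i)=0$ of degree at most $C$. The real set

$$
\Sigma=\{p_i=0,\ \partial_{t_i}p_i\ne0\ \text{for all }i\}
$$

is a manifold of dimension $r$. Its intersection with $\Lambda_k(B)$ is dense in $\Lambda_k(B)$, and is both open and closed in $\Sigma$. Hence $\Lambda_k(B)$ is the closure of a union of connected components of $\Sigma$. It is therefore semialgebraic of complexity at most $C$.

Only finitely many representations occur as targets of $\Lambda_k$. By Lemma 8.2, $B$ has finitely many equivariant diffeomorphism types.

*Step 3: there are finitely many $B'=Y/T$.* The map $B'\to B$ is a finite connected covering. Since $\pi_1(Y)$ is finite, so are $\pi_1(B')$ and $\pi_1(B)$. Thus $B$ has finitely many connected coverings, and the action of the connected group $SO(n)$ lifts to each in at most one way.

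*Step 4: $B'$ determines $\widehat M$.* The commuting actions of $SO(n)$ and $T$ on $Y$ are both free, so $H^2_{SO(n)}(B';\mathbb Z)=H^2_T(M;\mathbb Z)$. As $M$ is simply connected, there is an exact sequence of free abelian groups

$$
0\to H^2(BT;\mathbb Z)\to H^2_{SO(n)}(B';\mathbb Z)\to H^2(M;\mathbb Z)\to0.
$$

The first map is given by the equivariant Chern classes of $Y\to B'$.

Smooth $SO(n)$-equivariant circle bundles over $B'$ are classified by $H^2_{SO(n)}(B';\mathbb Z)$ [HY76, Mu01]. Let $\widehat Y\to B'$ be the equivariant torus bundle associated with a basis of this group. As an $SO(n)$-manifold, it depends only on $B'$.

Choose the basis to extend a basis of $H^2(BT;\mathbb Z)$. Then $\widehat Y$ is an equivariant torus bundle over $Y$. It descends to a torus bundle over $Y/SO(n)=M$ whose Chern classes form a basis of $H^2(M;\mathbb Z)$. Therefore $\widehat M\cong\widehat Y/SO(n)$, which completes the proof. ∎

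*Proof of Corollary 1.2.* The $S^3$-bundles over $S^4$ are 2-connected, so the first assertion follows from Theorem 1.1.

Since $\pi_3(M)=\pi_3(\widehat M)$, only finitely many groups occur as $\pi_3$ of a simply connected $n$-manifold with an entire Grauert tube. Let $N_c$ be the principal $SU(2)$-bundle over $S^4$ with second Chern number $c\ge1$. By [GZ00], both $N_c$ and the $S^2$-bundle $N_c/S^1$ admit nonnegative curvature, and both have $\pi_3=\mathbb Z/c$. Use $N_c/S^1$ for $n=6$, $N_c$ for $n=7$, and $(N_c/S^1)\times S^{n-6}$ for $n\ge8$. ∎

## 9. Further questions

The argument does not produce the finite list in Theorem 1.1. In particular, it does not say which $S^3$-bundles over $S^4$ are the exceptions in Corollary 1.2.

**Question 9.1.** Is every 2-connected 7-manifold with an entire Grauert tube diffeomorphic to a biquotient?

**Question 9.2.** What is the least possible value of $k(n)$ in Theorem 1.3?
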